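# A spectral gap for the lattice Schwinger model at all couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Kogut–Susskind Hamiltonian for quantum electrodynamics on a ring, with one staggered fermion, lattice spacing $a$, coupling $g$, bare mass $m$ and vacuum angle $\theta$. The electric field is not truncated.

For *all* $a,g>0$, we prove a spectral gap and exponential decay of electric field correlations, uniformly in the length of the ring, in two situations:

- The angle $\theta$ is not a multiple of $\pi$, and the mass is arbitrary.
- The angle is arbitrary, and $-g^2a/4\le m\le 0$. This covers both standard definitions of the massless lattice model.

The first statement confines all phase transitions to the angles $0$ and $\pi$, in agreement with Coleman's phase diagram. The second shows that the gap of the massless model does not close between strong and weak coupling. Both follow from an exclusion principle, by which the gap cannot close at two different angles. The proof uses planar percolation for the difference of two independent copies of the electric field.

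## 1. Introduction

The Schwinger model, or quantum electrodynamics in one space dimension, is the simplest gauge theory with dynamical fermions which has confinement, an anomaly and a vacuum angle. Its standard lattice version [KS75, BSK76] is the Hamiltonian

$$
H=J\sum_{x}\Big(L_x+\frac{\theta}{2\pi}\Big)^2+m\sum_x(-1)^x\chi_x^\dagger\chi_x-iw\sum_x\big(\chi_x^\dagger U_x\chi_{x+1}-\chi_{x+1}^\dagger U_x^\dagger\chi_x\big),
\tag{1.1}
$$

where $J=g^2a/2$ and $w=1/(2a)$. The sums run over $\mathbb Z/N\mathbb Z$, with $N\ge4$ even. The $\chi_x$ are fermionic annihilation operators, $L_x\in\mathbb Z$ is the electric field on the link $(x,x+1)$, and $U_x$ raises $L_x$ by one. The Hamiltonian acts on the states which satisfy Gauss's law,

$$
L_x-L_{x-1}=\chi_x^\dagger\chi_x-\mathbf 1_{x\text{ odd}}.
\tag{1.2}
$$

The expected phase diagram goes back to Coleman [Col76]. For non-negative mass, the model should be gapped except on a half-line $\theta=\pi$, $m\ge m_c$, which is a line of first-order transitions ending in a critical point. There is strong numerical evidence for this picture [HKCM82, BSBH02, DKPZ22].

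Proofs are available in solvable and perturbative regimes. The massless continuum model is a free massive boson [Sch62], and Fröhlich–Seiler [FS76] treated the continuum model for small $m/g$. On the lattice, general perturbation theory (see, e.g., [Yar06]) applies when the hopping is a small perturbation of a non-degenerate classical ground state. No exact solution of (1.1) is known, even at $m=0$. As far as we know, a volume-independent gap has not been proved for it outside perturbative regimes.

We prove such a gap with no small parameter. It holds for all masses when $\theta\notin\pi\mathbb Z$, and for all angles when the model is massless.

#### Motivation and related literature

First, the gap underlies much of the work on (1.1). The model is a benchmark for matrix product states [BCJC13] and for quantum simulation [Mar16], and the efficiency of matrix product states is usually explained by the gap. Likewise, extrapolating strong-coupling series to weak coupling, as in [BSK76], presupposes that the massless model has no transition on the way.

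Second, in imaginary time the electric field is an integer-valued random surface in a quadratic potential. For planar gradient surfaces, Sheffield [She05] proved uniqueness theorems by comparing two independent samples and using that a set and its complement cannot both percolate. Mihailescu–Peled [MP26] proved exponential decay at all temperatures for planar surfaces between two walls. They combine a comparison to a model in a field, planar non-coexistence, and the decision tree method of Duminil-Copin–Raoufi–Tassion [DRT19]. These are the works closest to ours in method, and we use both schemes. The local reflections of the height used in [MP26] are not available here, because charge conjugation in (1.1) involves a translation. We must also handle continuous time and unbounded heights.

### 1.1. Main results

For each $N$, the Hamiltonian has discrete spectrum and a simple lowest eigenvalue (Section 2.1). Let $\gamma$ be the difference of its two lowest eigenvalues, and let $\langle\cdot\rangle$ be the ground state expectation.

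For $c>0$, we call $H$ **$c$-massive** if $\gamma\ge c$ and

$$
|\langle ff'\rangle-\langle f\rangle\langle f'\rangle|\le c^{-1}|A|\,e^{-c\,\mathrm{dist}(A,B)}
\tag{1.3}
$$

for all sets of links $A,B$ and all $[-1,1]$-valued functions $f$ of $(L_x)_{x\in A}$ and $f'$ of $(L_x)_{x\in B}$. By (1.2), this includes functions of the fermion occupation numbers.

**Theorem 1.1 (All masses).** *Let $\mathcal K$ be a compact set of parameters $(a,g,m,\theta)$ with $a,g>0$, $m\in\mathbb R$ and $\theta\notin\pi\mathbb Z$. There is $c>0$ such that $H$ is $c$-massive for all parameters in $\mathcal K$ and all $N$.*

In particular, the whole region $0<\theta<\pi$ is a single gapped phase.

The massless model is defined either by $m=0$ [BSK76] or, so as to preserve a discrete chiral symmetry, by $m=-g^2a/8$ [DKPZ22]. The next result covers both choices.

**Theorem 1.2 (All angles).** *The same conclusion holds for every compact set of parameters with $a,g>0$, $\theta\in\mathbb R$ and $-g^2a/4\le m\le0$.*

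Both theorems come from the following statement about pairs of Hamiltonians.

**Theorem 1.3 (Exclusion principle).** *Let $\mathcal K$ be a compact set of tuples $(a,g,m,\theta,m',\theta')$ with $a,g>0$ and*

$$
\Delta:=\mathrm{dist}(\theta-\theta',2\pi\mathbb Z)>0,\qquad |m-m'|\le \frac{J\Delta}{2\pi}.
\tag{1.4}
$$

*There is $c>0$ such that, for every tuple in $\mathcal K$ and every $N$, at least one of $H(a,g,m,\theta)$ and $H(a,g,m',\theta')$ is $c$-massive.*

*Proof of Theorems 1.1 and 1.2.* By (2.2) below, being $c$-massive is invariant under charge conjugation $(m,\theta)\mapsto(m,-\theta)$ and under the chiral map $(m,\theta)\mapsto(-m-J/2,\theta-\pi)$. A point and its conjugate satisfy (1.4) when $\theta\notin\pi\mathbb Z$. A point and its chiral image satisfy (1.4) when $|2m+J/2|\le J/2$, that is, when $-g^2a/4\le m\le0$. ∎

**Remark 1.4.** Two questions remain open here.

- At $\theta\in\pi\mathbb Z$ and $m>0$, Theorem 1.3 shows that for each $N$ one of the two angles $0,\pi$ is massive. It does not say which. Coleman's picture predicts that $\theta=0$ always is.
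- Our constants are not explicit, and we do not prove that they are uniform as $a\to0$.

### 1.2. Organization of the paper and proof ideas

In Section 2 we represent the electric field as a height function on a space-time torus. The angle $\theta$ moves the center of its quadratic potential, and a full period of $\theta$ shifts all heights by $2$.

Let $X,Y$ be independent height functions, possibly with different centers, and set $E=\{X>Y\}$. Section 3 shows that if the model is not massive, then connections in $E$ decay slower than exponentially. Section 5 shows that $E$ then percolates as soon as the center of $X$ is raised and that of $Y$ is lowered.

The key observation is that $X-Y$ is even, so the complement of $E$ is $\{Y+2>X\}$. This is a set of the same kind as $E$, for the complementary arc of angles. If the model failed to be massive at two angles, we could put one angle in each arc, and both $E$ and its complement would percolate. Section 6 rules this out, and Section 7 concludes.

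The main technical step is in Section 4. We discretize time with a step $\varepsilon$, so a shift of the center acts on each vertex with strength only of order $\varepsilon$. The single-site inequality of [DRT19] therefore loses a factor $\varepsilon$. We instead use the four functions theorem to bound the influence of a whole space-time box by the response to the shift, uniformly in $\varepsilon$ and without truncating the heights.

## 2. Preliminaries and notation

### 2.1. The electric field as a height function

Let $\Omega_N$ be the set of $\eta\in\mathbb Z^{\mathbb Z/N\mathbb Z}$ with $\eta_x\equiv x \pmod 2$ and $|\eta_x-\eta_{x+1}|=1$. Call two elements adjacent if they differ at exactly one site, and let $\mathsf A$ be the adjacency operator on $\ell^2(\Omega_N)$. For $\xi=(\xi_0,\xi_1)\in\mathbb R^2$, write $\xi_x=\xi_{x\bmod 2}$ and define

$$
H_\xi=-w\mathsf A+V_\xi,\qquad V_\xi(\eta)=\kappa\sum_x(\eta_x-\xi_x)^2,\qquad \kappa=J/4 .
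$$

**Lemma 2.1.** *Under the substitution $\eta_x=2L_x+\mathbf 1_{x\text{ odd}}$, the Hamiltonian $H$ is unitarily equivalent, up to an additive constant, to $H_\xi$ with*

$$
\xi=\Big(-\frac\theta\pi-\frac{2m}J,\ \ 1-\frac\theta\pi+\frac{2m}J\Big).
\tag{2.1}
$$

*Proof.* Gauss's law reads $\eta_x-\eta_{x-1}=2\chi_x^\dagger\chi_x-1$. Hence the physical basis states are labeled by $\Omega_N$, and each has $N/2$ fermions. Up to a constant, the mass term equals $2m\sum_x(-1)^xL_x$. Completing the square gives $V_\xi$.

The operator $\chi_x^\dagger U_x\chi_{x+1}$ raises $\eta_x$ by $2$ if $x$ is a local minimum, and vanishes otherwise. Its fermionic sign is $+1$, except on the link closing the ring, where it is $(-1)^{N/2-1}$. The phase of each hopping term thus depends only on $x$. Conjugation by $\exp(i\sum_x\phi_xL_x)$, with suitable $\phi_x$, turns all hopping amplitudes into $-w$. ∎

The operator $\mathsf A$ is bounded and irreducible, and $V_\xi(\eta)\to\infty$ as $|\eta|\to\infty$. So $H_\xi$ has compact resolvent, and by Perron–Frobenius its lowest eigenvalue $e_0$ is simple, with a strictly positive normalized eigenfunction $\psi_0$. For fixed $N$, the gap is continuous in the parameters.

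The maps $\eta_x\mapsto\eta_x+2$, $\eta_x\mapsto1-\eta_{x+1}$ and $\eta_x\mapsto\eta_{x+1}+1$ preserve $\mathsf A$. By (2.1), they send $(m,\theta)$ to

$$
(m,\theta-2\pi),\qquad(m,-\theta),\qquad(-m-J/2,\ \theta-\pi),
\tag{2.2}
$$

respectively. Each preserves the property of being $c$-massive. The third is the chiral transformation of [DKPZ22].

### 2.2. The space-time measure

Let $\beta\ge4$ and $1/\varepsilon$ be integers, with $\varepsilon w\le1/4$. We view $\mathbb T=(\mathbb Z/N\mathbb Z)\times(\varepsilon\mathbb Z/\beta\mathbb Z)$ as a square grid, with time drawn vertically. On functions $h\colon\mathbb T\to\mathbb Z$ whose time slices $h_t$ lie in $\Omega_N$, define the probability measure

$$
P_\xi(h)\propto\prod_te^{-\varepsilon V_\xi(h_t)}\prod_{x,t}k\big(h(x,t+\varepsilon)-h(x,t)\big),
$$

where $k(0)=1$, $k(\pm2)=\varepsilon w$, and $k=0$ otherwise. A *jump* is a vertical edge along which $h$ changes. The measure is invariant under time translations, even space translations and $t\mapsto-t$.

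For fixed $N$, bounded real $f,f'$ and an integer $t\ge0$, we have

$$
\lim_{\beta\to\infty}\lim_{\varepsilon\to0}\mathrm{Cov}\big(f(h_0),f'(h_t)\big)
=\big(f\psi_0,e^{-t(H_\xi-e_0)}f'\psi_0\big)-\langle f\rangle\langle f'\rangle .
\tag{2.3}
$$

Indeed, the sum over configurations with $h_0=\eta$ and $n$ jumps is a Riemann sum for the corresponding term of the Dyson expansion in $w\mathsf A$. Its total weight is at most $C\frac{(2Nw\beta)^n}{n!}e^{-c(|\eta|_\infty-2n)_+^2}$, which is summable in $(\eta,n)$. The inner limit is therefore the thermal correlation, and the outer limit projects onto $\psi_0$.

### 2.3. Correlation inequalities

**Theorem 2.2 (Four functions theorem [AD78]).** *Let $f_1,\dots,f_4\ge0$ be functions on $\mathbb Z^n$ such that $f_1(\omega)f_2(\omega')\le f_3(\omega\vee\omega')f_4(\omega\wedge\omega')$ for all $\omega,\omega'$. Then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.*

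The original statement concerns finite distributive lattices, and extends to $\mathbb Z^n$ by monotone convergence.

Every edge factor of $P_\xi$, including the spatial constraint, is a log-concave function of the height difference on a coset of $2\mathbb Z$. Hence $P_\xi$ satisfies the FKG lattice condition. Theorem 2.2 then has the following standard consequences, which need no positivity assumption on the measure.

- **(FKG)** Increasing functions are positively correlated, also after conditioning on the values on any set of vertices.
- **(MON)** The conditional law given the values on a set is stochastically increasing in those values, among values of positive probability.

Also, $P_\xi$ is stochastically increasing in $\xi$.

### 2.4. Notation and a priori bounds

From now on we work along a sequence, indexed by $j$, in which $N,\beta\to\infty$ and $\varepsilon\to0$, while $(w,\kappa)$ stays in a compact subset of $(0,\infty)^2$. A **center** is a bounded sequence $\xi=(\xi^{(j)})$ in $\mathbb R^2$. We write

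$$
\xi\prec\zeta\quad\text{if}\quad \xi^{(j)}\le\zeta^{(j)}\text{ coordinatewise for all }j,\ \text{ and }\ \inf_j|\zeta^{(j)}-\xi^{(j)}|>0 .
$$

Equality in one coordinate is allowed. We write $\xi+2$ for $\xi+(2,2)$.

The index $j$ is usually suppressed. Constants do not depend on $j$, and are uniform over bounded sets of centers. Statements about boxes of a fixed size are meant for all sufficiently large $j$.

Set $\|(x,t)\|=\max(|x|/2,|t|)$, using distances on the torus. Let $\Gamma$ be the set of $(x,t)\in\mathbb T$ with $x$ even and $t$ an integer. For $z\in\Gamma$ and integer $r\ge1$, let

$$
Q_r(z)=\{y\in\mathbb T:\|y-z\|\le r\},\qquad\partial Q_r(z)=\{y\in\mathbb T:\|y-z\|=r\},\qquad Q_r=Q_r(0).
$$

**Lemma 2.3.**

1. *A given vertical edge is a jump with probability at most $4\varepsilon w$. Two given distinct edges of one column are both jumps with probability at most $(4\varepsilon w)^2$.*
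2. *For each $r$ there is $p_r>0$ such that $P_\xi(h\ge2\text{ on }Q_r)\ge p_r$ and $P_\xi(h\le-2\text{ on }Q_r)\ge p_r$.*

*Proof.* The partition function is $Z(\kappa)=\operatorname{tr}T^n$, where $n=\beta/\varepsilon$ and $T=D\Pi K\Pi D$. Here $D=e^{-\varepsilon V_\xi/2}$, $\Pi$ is the projection onto $\ell^2(\Omega_N)$, and $K=\bigotimes_x(1+\varepsilon wS_x)$, with $S_x$ the sum of the two shifts $\eta_x\mapsto\eta_x\pm2$.

Requiring a jump in column $x$ replaces the factor $1+\varepsilon wS_x$ by $\varepsilon wS_x$. Call the resulting operator $T_x$. Since the $S_x$ commute and $\|S_x\|\le2$, we have $T>0$ and $-4\varepsilon wT\le T_x\le4\varepsilon wT$. Thus $T_x=T^{1/2}BT^{1/2}$ with $\|B\|\le4\varepsilon w$. The probabilities in part 1 have the form $\operatorname{tr}(BT^n)/Z$ and $\operatorname{tr}(BT^lBT^{n-l})/Z$. Hölder's inequality for traces bounds them by $\|B\|$ and $\|B\|^2$.

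For part 2 we first bound a second moment. From $T\le\|K\|D^2$, applied with $\kappa/2$, we get

$$
Z(\kappa/2)\le e^{2wN\beta}\sum_\eta e^{-\beta V_\xi(\eta)/2}\le e^{CN\beta}.
$$

A configuration with values in $\{0,1\}$ gives $Z(\kappa)\ge e^{-CN\beta}$. By Jensen's inequality, the mean of $\frac\varepsilon2\sum_tV_\xi(h_t)$ is at most $\log(Z(\kappa/2)/Z(\kappa))$. Translation invariance then gives $\mathbb E\,h(y)^2\le C$ for every $y$.

Consider the rectangle $|x|\le R$, $0\le t\le2$, with $R$ a multiple of $4$. Except with probability $C/R$, we have $|h|\le R/4$ on its horizontal sides, and each vertical side has at most $R/8$ jumps. Fix $R\ge8$ so large that $h\ge-R/2$ on the whole boundary with probability at least $1/2$.

Let $\eta^*$ be the time-independent configuration equal to $-R/2$ on even columns and $-R/2-1$ on odd columns. By (MON), $P_\xi(h(0,1)\ge4)$ is at least half the probability of this event in the rectangle with boundary values $\eta^*$.

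The partition function in the rectangle is at most $(1+2\varepsilon w)^{4R/\varepsilon}\le e^{8Rw}$. A fixed sequence of $l$ raises of local minima in $|x|<R$ takes $\eta^*$ to a configuration with value $4$ at $x=0$. Perform these raises at any $l$ steps of the first time unit, and undo them in the second. These configurations have total weight at least

$$
e^{-C}\Big[\binom{1/\varepsilon}{l}(\varepsilon w)^l\Big]^2\ge c .
$$

Hence there is $c_0>0$ such that $P_\xi(h(y)\ge2)\ge c_0$ at every vertex $y$.

By part 1, we have $h\ge2$ on a given vertical segment of length $c_0/(8w)$ with probability at least $c_0/2$. Cover $Q_r$ by boundedly many such segments and apply (FKG). The other bound follows from the symmetry $(h,\xi)\mapsto(-h,-\xi)$. ∎

## 3. A percolation criterion for the gap

For centers $\xi,\zeta$, let $X\sim P_\xi$ and $Y\sim P_\zeta$ be independent, and set

$$
E=\{y\in\mathbb T:X(y)>Y(y)\},\qquad F=\mathbb T\setminus E .
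$$

Since $X-Y$ is even, $F=\{Y+2>X\}$. Therefore

$$
F\text{ at }(\xi,\zeta)\text{ has the same law as }E\text{ at }(\zeta+2,\xi).
\tag{3.1}
$$

We write $A\leftrightarrow B$ if a nearest-neighbor path in $E$ joins $A$ to $B$. Let $\varrho_n(\xi,\zeta)=\mathbb P(0\leftrightarrow\partial Q_n)$, and define $\varrho_n^F$ in the same way using paths in $F$.

Set $p=p_1^2$. Each of the events $Q_1\subset E$ and $Q_1\subset F$ has probability at least $p$. Using (FKG) for the pair $(X,-Y)$, we obtain

$$
\mathbb P(Q_1\leftrightarrow\partial Q_n)\le\varrho_n/p,\qquad1-\varrho_n\ge p .
\tag{3.2}
$$

**Definition 3.1.** We say that $E$ *percolates* at $(\xi,\zeta)$ if $\inf_n\liminf_j\varrho_n(\xi,\zeta)>0$, and likewise for $F$. A center $\xi$ is *critical* if $\varrho_{n_j}(\xi,\xi)^{1/n_j}\to1$ for some integers $n_j\to\infty$.

The next proposition uses the cluster swapping argument of [vdB93, She05].

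**Proposition 3.2.** *Let $N_j\to\infty$, and let $\xi,\xi'$ be centers. Suppose that for each $j$, neither $H_{\xi^{(j)}}$ nor $H_{\xi'^{(j)}}$ is $\frac1j$-massive. Then $\beta_j$ and $\varepsilon_j$ can be chosen so that $\xi$ and $\xi'$ are both critical.*

*Proof.* Let $X,Y\sim P_\xi$ be independent, and let $f,f'$ be $[-1,1]$-valued functions of the heights on $A,B\subset\mathbb T$. Then

$$
2\,\mathrm{Cov}(f,f')=\mathbb E\big[(f(X)-f(Y))(f'(X)-f'(Y))\big].
$$

Exchanging $X$ and $Y$ on the components of $\{X\ne Y\}$ which meet $A$ is a measure-preserving involution. If these components miss $B$, it changes the sign of the integrand. So only configurations in which one component meets both $A$ and $B$ contribute.

The sign of $X-Y$ is constant on each component, unless $X$ and $Y$ jump on a common edge. By Lemma 2.3, the latter has probability at most $16N\beta\varepsilon w^2$. Thus

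$$
|\mathrm{Cov}(f,f')|\le4\,\mathbb P(A\leftrightarrow B)+32N\beta\varepsilon w^2 .
\tag{3.3}
$$

Fix $j\ge3$. We claim that there are $f,f'$, with $A$ in the time-zero slice and $B$ at spatial or temporal distance $d_j\ge j$ from $A$, for which the right side of (2.3) exceeds $|A|e^{-d_j/j}$ in absolute value.

- If (1.3) fails with $c=1/j$, take the offending functions. Covariances are at most $1$, so their distance is at least $j\log j$.
- If $\gamma<1/j$, take a real normalized first excited eigenfunction $\psi_1$, a configuration $\eta$ with $\psi_1(\eta)\ne0$, and $f=f'=\mathbf 1_{\{\eta\}}$. The right side of (2.3) is at least $\psi_0(\eta)^2\psi_1(\eta)^2e^{-\gamma t}$. This exceeds $N_je^{-t/j}$ for a large integer $t=d_j$.

Make these choices for both $\xi$ and $\xi'$. Then take $\beta_j$ large (at least twice both distances), and $\varepsilon_j\le1/j$ small, so that (2.3) and (3.3) give $4\,\mathbb P(A\leftrightarrow B)>|A|e^{-d_j/j}$ in both cases.

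Each point of $A$ is equal or adjacent to a point of $\Gamma$. By (3.2), $\mathbb P(A\leftrightarrow B)\le|A|\varrho_{n_j}/p$ with $n_j=\lfloor(d_j-1)/2\rfloor$. Hence $\varrho_{n_j}\ge\frac p4e^{-d_j/j}$, and so $\varrho_{n_j}^{1/n_j}\to1$. ∎

## 4. Domination of local changes by a shift of the center

A **rising path** is an affine family of pairs of centers $(\xi^s,\zeta^s)$, $s\in[0,1]$, with $\xi^0\prec\xi^1$ and $\zeta^1\prec\zeta^0$. Fix such a path, and let $\mu=\mu_s$ be the law of $\omega=(X,-Y)$. This measure satisfies the FKG lattice condition and is stochastically increasing in $s$. The set $E$ is an increasing function of $\omega$.

For each $j$, choose a parity of columns on which $\xi^1-\xi^0$ is largest, and call the values of $X$ in these columns *active coordinates* of $\omega$. Do the same for $-Y$, using $\zeta^0-\zeta^1$.

For increasing $f$ with values in $[0,1]$, differentiating the weight gives

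$$
\frac{d}{ds}\mu_s(f)=2\kappa\varepsilon\sum_{x,t}\mathrm{Cov}\Big(f,\ (\xi^1_x-\xi^0_x)X(x,t)-(\zeta^0_x-\zeta^1_x)Y(x,t)\Big).
$$

By (FKG), it follows that

$$
\frac{d}{ds}\mu_s(f)\ge c\,\varepsilon\sum_{i\text{ active}}\mathrm{Cov}(f,\omega_i).
\tag{4.1}
$$

For a box $Q=Q_r(z)$, let $Q^*$ be the set of active coordinates located in $Q$, and set

$$
G_Q^+=\{\omega\ge2\text{ on }Q^*\},\qquad G_Q^-=\{\omega\le-2\text{ on }Q^*\}.
$$

Both events have probability at least $p_r^2$. Horizontal neighbors differ by one, so on $G_Q^+$ *all* coordinates in $Q$ are positive, and $Q\subset E$. On $G_Q^-$ they are all negative, and $Q\subset F$.

Define the influence of $Q$ on an increasing function $f$ by

$$
I_Q(f)=\mu(f\mid G_Q^+)-\mu(f\mid G_Q^-).
$$

This is a block version of the conditional influence of [GG06]. For $S\subset\mathbb T$, write $\omega_S$ for the coordinates located in $S$, and $f_S=\mu(f\mid\omega_S)$. By (MON), $f_S$ is increasing on the support of $\omega_S$.

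### 4.1. The influence of a box

**Lemma 4.1.** *Let $\eta,\eta'$ be random configurations on $S$ which agree outside $Q$, each distributed as $\omega_S$. Using independent extra randomness, one can construct $\eta^\pm$ and $\eta'^\pm$, distributed as $\omega_S$ under $\mu(\cdot\mid G_Q^\pm)$, such that almost surely, for every increasing $\Phi$,*

$$
|\Phi(\eta)-\Phi(\eta')|\le\Phi(\eta^+)-\Phi(\eta^-)+\Phi(\eta'^+)-\Phi(\eta'^-).
\tag{4.2}
$$

*If $\Phi=f_S$ with $f$ bounded and increasing, the right side has mean at most $2I_Q(f)$.*

*Proof.* By (FKG) and Strassen's theorem, we can arrange that $\eta^-\le\eta\le\eta^+$ and $\eta'^-\le\eta'\le\eta'^+$. Then $\eta^-\le\eta'^+$. Outside $Q$ this holds because $\eta=\eta'$, and inside $Q$ because one is negative and the other positive. Therefore

$$
\Phi(\eta)-\Phi(\eta')\le\Phi(\eta^+)-\Phi(\eta'^-),\qquad 0\le\Phi(\eta'^+)-\Phi(\eta^-).
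$$

Adding these and using symmetry gives (4.2).

For the last claim, (FKG) conditioned on $\omega_S$ gives $\mu(f_S\mid G_Q^+)\le\mu(f\mid G_Q^+)$, and the reverse inequality for $G_Q^-$. ∎

Taking $S=Q$ and $\eta,\eta'$ independent, we obtain

$$
\mu\big(|f_Q-\mu(f)|\big)\le2I_Q(f).
\tag{4.3}
$$

The following estimate is the main tool of the paper.

**Proposition 4.2.** *For each $r$ there is $C_r$ such that, for all $s\in[0,1]$ and all increasing $f$ with values in $[0,1]$,*

$$
\sum_{z\in\Gamma}I_{Q_r(z)}(f)\le C_r\frac d{ds}\mu_s(f).
$$

*Proof.* Let $Q=Q_r(z)$ and $U=\varepsilon\sum_{i\in Q^*}\omega_i$. Each coordinate lies in a bounded number of these boxes. By (4.1), it therefore suffices to prove $I_Q(f)\le C_r\mathrm{Cov}(f,U)$. Write $\bar f=\mu(f)$ and $q=p_r^2$.

*Step 1: smoothing the event $G_Q^+$.* Let $\delta\in(0,1)$, and define

$$
u=\varepsilon\,\#\{i\in Q^*:\omega_i<2\},\qquad\varphi=(1-u/\delta)_+,\qquad W=\{0<u<\delta\}.
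$$

The function $\varphi$ takes values in $[0,1]$, equals $1$ on $G_Q^+$, and vanishes outside $G_Q^+\cup W$. Since $u$ is decreasing and $U+u$ is increasing, $U/\delta-\varphi$ is increasing. By (FKG),

$$
\delta^{-1}\mathrm{Cov}(f,U)\ge\mathrm{Cov}(f,\varphi)\ge q\big(\mu(f\mid G_Q^+)-\bar f\big)-\mu\big((\bar f-f_Q)_+\mathbf 1_W\big).
\tag{4.4}
$$

*Step 2: $W$ is unlikely.* On $W$, some active column has a maximal run of values below $2$ of duration less than $\delta$. That column has a jump within time $\delta$ of the top or bottom of $Q$, or two jumps within time $\delta$ of each other. By Lemma 2.3, this has probability at most $8w\delta+32rw^2\delta$ per column. Hence $\mu(W)\le C'\delta$, with $C'$ depending on $r$.

*Step 3: the error is small relative to the influence.* If $\omega'\in G_Q^-$, then $u(\omega\vee\omega')=u(\omega)$. Also, $(\bar f-f_Q)_+$ is decreasing. So Theorem 2.2 applies with

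$$
f_1=\mu\cdot(\bar f-f_Q)_+\mathbf 1_W,\quad f_2=\mu\cdot\mathbf 1_{G_Q^-},\quad f_3=\mu\cdot\mathbf 1_W,\quad f_4=\mu\cdot(\bar f-f_Q)_+ .
$$

By (4.3), $\sum f_4=\frac12\mu(|f_Q-\bar f|)\le I_Q(f)$. Thus

$$
\mu\big((\bar f-f_Q)_+\mathbf 1_W\big)\le\frac{C'\delta}{q}\,I_Q(f).
$$

Insert this into (4.4). The same argument with the order reversed gives the same lower bound, with $\bar f-\mu(f\mid G_Q^-)$ in place of $\mu(f\mid G_Q^+)-\bar f$. Adding the two bounds yields

$$
2\delta^{-1}\mathrm{Cov}(f,U)\ge\big(q-2C'\delta/q\big)I_Q(f).
$$

It remains to fix $\delta\le q^2/(4C')$. ∎

### 4.2. Adding and removing random boxes

Mark each $z\in\Gamma$ with probability $\lambda$, independently of everything else. Let $M_{r,\lambda}$ be the union of the boxes $Q_r(z)$ over marked $z$. We write $\mathbb P_s$ for the joint law of the marks and of $\omega\sim\mu_s$.

**Corollary 4.3.** *For each $r$ there is $\lambda_r>0$ such that, for $\lambda\le\lambda_r$, $s\le\frac34$, and every increasing family $\mathcal A$ of subsets of $\mathbb T$,*

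$$
\mathbb P_s(E\cup M_{r,\lambda}\in\mathcal A)\le\mathbb P_{s+1/4}(E\in\mathcal A),
\tag{4.5}
$$

$$
\mathbb P_s(E\in\mathcal A)\le\mathbb P_{s+1/4}(E\setminus M_{r,\lambda}\in\mathcal A).
\tag{4.6}
$$

*Proof.* We compare partial derivatives, as in [AG91]. Write $M=M_{r,\lambda}$ and $f_\lambda(\omega)=\mathbb P(E\cup M\in\mathcal A\mid\omega)$. Russo's formula gives

$$
\partial_\lambda\mu_s(f_\lambda)=\frac1{1-\lambda}\sum_{z\in\Gamma}\Big[\mathbb P_s\big(E\cup M\cup Q_r(z)\in\mathcal A\big)-\mathbb P_s(E\cup M\in\mathcal A)\Big].
$$

Couple $\omega\le\omega^+$ with $\omega^+\sim\mu(\cdot\mid G_{Q_r(z)}^+)$. Then $E(\omega^+)\supset E(\omega)\cup Q_r(z)$, so the bracket is at most $I_{Q_r(z)}(f_\lambda)$. For $\lambda\le\frac12$, Proposition 4.2 gives

$$
|\partial_\lambda\mu_s(f_\lambda)|\le2C_r\,\partial_s\mu_s(f_\lambda).
$$

The same bound holds with $E\setminus M$ in place of $E\cup M$, using $G^-_{Q_r(z)}$. Integrating along straight lines in the $(s,\lambda)$-plane proves both claims, with $\lambda_r=\min(\frac12,\frac1{8C_r})$. ∎

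## 5. Exponential decay via the OSSS inequality

We need a block form of the OSSS inequality [OSSS05]. Its proof follows the one for monotonic measures in [DRT19], with Lemma 4.1 replacing the single-site estimate. For another extension to unbounded spins, see [PV26].

Partition $\mathbb T$ into the blocks $B_z=z+\{0,1\}\times([0,1)\cap\varepsilon\mathbb Z)$, $z\in\Gamma$. The block $B_z$ and all its neighboring vertices lie in $Q_1(z)$. A *decision tree* queries $\omega$ one block at a time. It chooses the next block, and whether to stop, from the values already seen.

**Lemma 5.1.** *Let $f$ be the indicator of an increasing event. Suppose that a decision tree determines $f$ and queries $B_z$ with probability $\delta_z$. Then*

$$
\mathrm{Var}(f)\le\sum_{z\in\Gamma}\delta_z\,I_{Q_1(z)}(f).
$$

*Proof.* We can sample $\omega$ block by block, and coordinate by coordinate within each block, by feeding independent uniform variables into the conditional quantile functions. The outcome has law $\mu$, provided that the choice of each block does not look at the uniform variables used at that step or later. By (MON), the outcome is increasing in the values already assigned.

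Let $(\mathsf U_i)$ and $(\mathsf V_i)$ be independent sequences of uniform vectors, one vector per step. Sample $\omega$ from $\mathsf U$, in the order $B_{z_1},B_{z_2},\dots$ chosen by the tree. After the tree stops, at step $\tau$, take the remaining blocks in a fixed order.

Let $\omega^k$ be sampled in this same order, using $\mathsf U_i$ for $k<i\le\tau$ and $\mathsf V_i$ otherwise. Then $f(\omega^0)=f(\omega)$, while $\omega^\tau$ has law $\mu$ conditionally on $\mathsf U$. Hence

$$
2\mathrm{Var}(f)=\mathbb E|f(\omega^0)-f(\omega^\tau)|\le\sum_{k\ge1}\mathbb E\Big[\mathbf 1_{k\le\tau}\,|f(\omega^{k-1})-f(\omega^k)|\Big].
$$

Condition on $\mathsf U_1,\dots,\mathsf U_{k-1}$. This determines $z_1,\dots,z_k$ and whether $k\le\tau$. Suppose that $k\le\tau$, and let $\eta,\eta'$ be the restrictions of $\omega^{k-1},\omega^k$ to $S=B_{z_1}\cup\dots\cup B_{z_k}$. Each has the law of $\omega_S$ under $\mu$, and they agree outside $B_{z_k}$.

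The two samples are completed with the same later variables in the same order. So $f(\omega^{k-1})=\Phi(\eta)$ and $f(\omega^k)=\Phi(\eta')$ for a random increasing function $\Phi$. Given $(\mathsf U_i,\mathsf V_i)_{i\le k}$, the mean of $\Phi$ at each fixed configuration is $f_S$, because every later step uses a fresh uniform vector.

Apply (4.2) with $Q=Q_1(z_k)$, and average first over the later variables. By Lemma 4.1, the conditional mean of $|f(\omega^{k-1})-f(\omega^k)|$ is at most $2I_{Q_1(z_k)}(f)$. Summing over $k$ proves the lemma. ∎

**Proposition 5.2.** *If $\xi$ is critical and $\xi^-\prec\xi\prec\xi^+$, then $E$ percolates at $(\xi^+,\xi^-)$.*

*Proof.* Use the rising path from $(\xi,\xi)$ to $(\xi^+,\xi^-)$. Write $\varrho_n(s)$ for the connection probability along it, and set

$$
\sigma_n(s)=\frac1n\Big(1+\sum_{d=1}^n\varrho_d(s)\Big).
$$

Both $\varrho_n$ and $\sigma_n$ are non-decreasing in $s$ and non-increasing in $n$.

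*Step 1: a differential inequality.* For $1\le k\le n$, consider the following tree. It first queries the blocks meeting $\partial Q_k$. It then repeatedly queries a block which meets $Q_n$ and contains a neighbor of a vertex known to be connected to $\partial Q_k$ in $E\cap Q_n$. This determines whether $0\leftrightarrow\partial Q_n$.

A queried block $B_z$ has $\|z\|\le n$. If $d=|\,\|z\|-k|\ge2$, it is queried only if $Q_1(z)\leftrightarrow\partial Q_d(z)$. By (3.2), the average of $\delta_z$ over $k$ is therefore at most $3\sigma_n/p$.

Lemma 5.1, Proposition 4.2 and the bound $1-\varrho_n\ge p$ now give $\varrho_n'\ge c_1\varrho_n/\sigma_n$ for all $n$. Integrating, we get for $s<s'$

$$
\varrho_n(s)\le\exp\big(-c_1(s'-s)/\sigma_n(s')\big).
\tag{5.1}
$$

*Step 2: iteration.* We use an iteration of Menshikov's type [Men86]. Put $u_i=2^{-i}u_0$ and $b_i=c_1^{-1}u_i\log(4/u_i)$, with $u_0\in(0,1)$ so small that $\sum_ib_i\le\frac13$.

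Suppose that $E$ does not percolate at $s=1$. Then there is $n_0$ such that $\sigma_{n_0}(1)\le u_0$ for infinitely many $j$. We restrict attention to these $j$.

If $\sigma_n(s')\le u_i$, then (5.1) gives $\varrho_n(s'-b_i)\le u_i/4$. Since $\sigma_{4n}\le\frac14\sigma_n+\varrho_n$, it follows that $\sigma_{4n}(s'-b_i)\le u_{i+1}$. By induction $\sigma_{4^in_0}(\frac23)\le u_i$, and so $\sigma_n(\frac23)\le Cn^{-1/2}$ for all $n$.

Now (5.1) gives $\varrho_n(\frac13)\le e^{-c\sqrt n}$, whence $\sigma_n(\frac13)\le C/n$. One more application gives $\varrho_n(0)\le e^{-cn}$ for all $n$ and infinitely many $j$. This contradicts the criticality of $\xi$. ∎

## 6. Non-coexistence

Planar non-coexistence theorems, such as those of [GKR88, She05], concern infinite-volume measures on a fixed lattice. We need a version on tori which is uniform in the time step. We derive it from Section 4.

**Proposition 6.1.** *Along a rising path, if $E$ percolates at $s=0$, then $F$ does not percolate at $s=1$.*

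*Proof.* Fix $\varrho>0$ such that, for each $n$, we have $\varrho_n(0)\ge\varrho$ for all large $j$. Below, $j$ is always taken large after all box sizes are fixed, so that no box wraps around the torus.

*Step 1: connecting two points.* Let $\ell\ge1$ and $z_\pm=(\pm2\ell,0)$. We claim that there is $n\ge2\ell$ with

$$
\mathbb P_{1/4}(z_-\leftrightarrow z_+\text{ in }Q_{2n})\ge\varrho^2/2 .
\tag{6.1}
$$

We count clusters while sprinkling, a device used for instance in [BT17]. Work at $s=0$, with $M=M_{\ell,\lambda}$. Let $\mathcal N$ be the number of components of $(E\cup M)\cap Q_n$ which contain a vertex of $E\cap\partial Q_n$. Adding marks cannot increase $\mathcal N$.

The number $\mathcal N$ is at most the number of arcs of $E$ on the cycle $\partial Q_n$. On the vertical sides of this cycle, membership in $E$ changes only where $X$ or $Y$ jumps. Hence $\mathbb E\mathcal N\le Cn$ by Lemma 2.3.

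For $z\in\Gamma\cap Q_{n-\ell}$, let $D_z$ be the event that $z+z_-$ and $z+z_+$ lie in two different components counted by $\mathcal N$. On $D_z$ the point $z$ is unmarked, and marking it decreases $\mathcal N$. By Russo's formula,

$$
\sum_z\mathbb P_0(D_z)\le-\partial_\lambda\mathbb E\mathcal N .
$$

The sum has at least $n^2$ terms. Integrating over $\lambda$, we find $\lambda\le\lambda_\ell$ and $z$ with $\mathbb P_0(D_z)\le C/(\lambda_\ell n)$. Choose $n$ so that this is at most $\varrho^2/2$.

By (FKG), both points $z+z_\pm$ are connected to $\partial Q_n$ in $E$ with probability at least $\varrho_{2n}(0)^2\ge\varrho^2$. They are thus connected to each other in $(E\cup M)\cap Q_n$ with probability at least $\varrho^2/2$. Applying (4.5) and translating by $-z$ gives (6.1).

*Step 2: avoiding a box.* Let $k\ge1$. Choose $\ell>k$ with $(1-\lambda_k)^{2\ell-1}\le\varrho^2/4$, and then choose $n$ as in Step 1. By (4.6), at $s=\frac12$ the points $z_\pm$ are connected in $(E\setminus M_{k,\lambda_k})\cap Q_{2n}$ with probability at least $\varrho^2/2$.

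With probability at least $1-\varrho^2/4$, some point $(2i,0)$ with $|i|<\ell$ is marked. The marks are independent of $E$. Hence there is a deterministic $z=(2i,0)$ with $|i|<\ell$ and

$$
\mathbb P_{1/2}\big(z_-\leftrightarrow z_+\text{ in }Q_{2n}\setminus Q_k(z)\big)\ge\varrho^2/4 .
$$

*Step 3: surrounding a box.* We use the reflection argument of [GKR88]. Along a path as in Step 2, the angle seen from $z$ changes by an odd multiple of $\pi$. Let $A_+$ and $A_-$ be the events that such a path exists with positive and negative change, respectively.

These events are increasing, and $t\mapsto-t$ exchanges them. Each therefore has probability at least $\varrho^2/8$. By (FKG), both occur with probability at least $b:=\varrho^4/64$.

On $A_+\cap A_-$, the set $(E\cap Q_{2n})\setminus Q_k(z)$ contains a closed walk with non-zero winding number around $z$. Every lattice path from $Q_k(z)$ to $\partial Q_{4n}(z)$ meets this walk. So the increasing event

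$$
\mathcal C=\{\text{no path in }F\text{ joins }Q_k\text{ to }\partial Q_{4n}\}
$$

satisfies $\mu_s(\mathcal C)\ge b$ for all $s\ge\frac12$. The constant $b$ does not depend on $k$.

*Step 4: conclusion.* Set $\Theta(s)=\inf_r\limsup_j\varrho_r^F(s)$. Fix $\frac12\le s<s'\le1$ and $r\le k$.

By the mean value theorem, the derivative of the probability of $\mathcal C$ is at most $1/(s'-s)$ at some $s^*\in[s,s']$. By Proposition 4.2, there is $z\in\Gamma\cap Q_k$ such that, at $s^*$,

$$
I_{Q_r(z)}(\mathbf 1_{\mathcal C})\le\frac{C_r}{(s'-s)k^2}.
$$

Let $\mathcal D$ be the event that a path in $F$ joins $z$ to $\partial Q_r(z)$. It depends only on the coordinates in $Q_r(z)$, so (4.3) bounds $|\mathrm{Cov}(\mathbf 1_{\mathcal C},\mathbf 1_{\mathcal D})|$ by twice this influence.

If a path in $F$ joins $z$ to $\partial Q_{5n}(z)$, then $\mathcal D$ occurs and $\mathcal C$ does not. Since $\varrho^F$ is non-increasing in $s$,

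$$
\varrho_{5n}^F(s')\le\mu_{s^*}(\mathcal D\setminus\mathcal C)\le(1-b)\varrho_r^F(s)+\frac{2C_r}{(s'-s)k^2}.
$$

Let $j\to\infty$, then $k\to\infty$, and then $r\to\infty$. This gives $\Theta(s')\le(1-b)\Theta(s)$ whenever $\frac12\le s<s'\le1$. Dividing $[\frac12,1]$ into arbitrarily many intervals, we conclude that $\Theta(1)=0$. ∎

## 7. Proof of the exclusion principle

*Proof of Theorem 1.3.* Suppose that the theorem fails. Then for each $j$ there are a tuple in $\mathcal K$ and a length $N_j$ for which neither Hamiltonian is $\frac1j$-massive.

For fixed $N$, the gap is bounded below on compact sets, and (1.3) holds once $c^{-1}e^{-cN}\ge1$. Hence $N_j\to\infty$.

By the first symmetry in (2.2), we may assume that $\theta-\theta'=\pi d$ with $d\in(0,2)$. By compactness, $d$ is bounded away from $0$ and $2$. Let $\xi,\xi'$ be the centers given by (2.1). Then

$$
\xi'-\xi=\Big(d+\frac{2(m-m')}J,\ \ d-\frac{2(m-m')}J\Big).
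$$

Condition (1.4) says that $2|m-m'|/J\le\min(d,2-d)$. Therefore

$$
\xi\prec\xi'\prec\xi+2 .
$$

By Proposition 3.2, we can choose the tori so that $\xi$ and $\xi'$ are both critical. Put $u=\frac12(\xi+\xi')$ and $v=\frac12(\xi'+\xi+2)$, so that

$$
v-2\prec\xi\prec u\prec\xi'\prec v .
$$

Since $\xi$ is critical, Proposition 5.2 shows that $E$ percolates at the midpoint of the segment from $(\xi,\xi)$ to $(u,v-2)$. Proposition 6.1, applied to the second half of this segment, shows that $F$ does not percolate at $(u,v-2)$. By (3.1), $E$ does not percolate at $(v,u)$.

But $\xi'$ is critical and $u\prec\xi'\prec v$, so $E$ does percolate at $(v,u)$ by Proposition 5.2. This is a contradiction. ∎

## References

[AD78] R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. *Z. Wahrsch. Verw. Gebiete* 43 (1978).

[AG91] M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63 (1991).

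[BCJC13] M. C. Bañuls, K. Cichy, K. Jansen and J. I. Cirac. The mass spectrum of the Schwinger model with Matrix Product States. arXiv:1305.3765.

[BSBH02] T. Byrnes, P. Sriganesh, R. J. Bursill and C. J. Hamer. Density matrix renormalization group approach to the massive Schwinger model. *Phys. Rev. D* 66 (2002).

[BSK76] T. Banks, L. Susskind and J. Kogut. Strong-coupling calculations of lattice gauge theories: (1+1)-dimensional exercises. *Phys. Rev. D* 13 (1976).

[BT17] I. Benjamini and V. Tassion. Homogenization via sprinkling. *Ann. Inst. Henri Poincaré Probab. Stat.* 53 (2017).

[Col76] S. Coleman. More about the massive Schwinger model. *Ann. Physics* 101 (1976).

[DKPZ22] R. Dempsey, I. R. Klebanov, S. S. Pufu and B. Zan. Discrete chiral symmetry and mass shift in lattice Hamiltonian approach to Schwinger model. arXiv:2206.05308.

[DRT19] H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019).

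[FS76] J. Fröhlich and E. Seiler. The massive Thirring–Schwinger model (QED₂): convergence of perturbation theory and particle structure. *Helv. Phys. Acta* 49 (1976).

[GG06] B. T. Graham and G. R. Grimmett. Influence and sharp-threshold theorems for monotonic measures. *Ann. Probab.* 34 (2006).

[GKR88] A. Gandolfi, M. Keane and L. Russo. On the uniqueness of the infinite occupied cluster in dependent two-dimensional site percolation. *Ann. Probab.* 16 (1988).

[HKCM82] C. J. Hamer, J. Kogut, D. P. Crewther and M. M. Mazzolini. The massive Schwinger model on a lattice: background field, chiral symmetry and the string tension. *Nucl. Phys. B* 208 (1982).

[KS75] J. Kogut and L. Susskind. Hamiltonian formulation of Wilson's lattice gauge theories. *Phys. Rev. D* 11 (1975).

[Mar16] E. A. Martinez et al. Real-time dynamics of lattice gauge theories with a few-qubit quantum computer. *Nature* 534 (2016).

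[Men86] M. V. Menshikov. Coincidence of critical points in percolation problems. *Soviet Math. Dokl.* 33 (1986).

[MP26] M. Mihailescu and R. Peled. Entropic repulsion to the middle layer. arXiv:2609.07578.

[OSSS05] R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree has an influential variable. *Proc. 46th FOCS* (2005).

[PV26] C. Panagiotis and W. Veitch. Subcritical sharpness for real-valued spin models. arXiv:2605.31344.

[Sch62] J. Schwinger. Gauge invariance and mass. II. *Phys. Rev.* 128 (1962).

[She05] S. Sheffield. *Random Surfaces.* Astérisque 304 (2005).

[vdB93] J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. *Comm. Math. Phys.* 152 (1993).

[Yar06] D. A. Yarotsky. Ground states in relatively bounded quantum perturbations of classical lattice systems. *Comm. Math. Phys.* 261 (2006).
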